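\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S\arabic{lemma}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{procedure}{Algorithm}

\title{\bfseries On the quartic limit for quantum speedups\\ under symmetric promises}
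\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many query problems come with a promise that restricts which symbols occur in the input but not where they occur. We consider arbitrary Boolean functions on such symmetric promises, with no invariance required of the function and no bound on the alphabet. We prove that the randomized and quantum query complexities satisfy $R(f)=O(Q(f)^4\log Q(f))$. When the promise is a single orbit, such as the set of permutations or a Hamming slice, we prove the deterministic bound $D(f)=O(Q(f)^4)$. The exponent four is optimal in both statements. Ben-David obtained the exponent $12$ for a single orbit and $12(M-1)$ for alphabets of constant size $M$, and left open whether any polynomial relation holds for unrestricted alphabets. The proof constructs a nested family of small sets of coordinates on which every quantum algorithm must place query weight. It also applies to adjacency matrices, and rules out superpolynomial speedups under every promise on graphs that is closed under isomorphism.
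\end{abstract}

\section{Introduction}
\subsection{Background}
Query complexity counts the input entries that an algorithm must read in order to evaluate a function $f$. We write $D(f)$, $R(f)$, and $Q(f)$ for the deterministic, bounded-error randomized, and bounded-error quantum versions. For total functions, \citet{beals} proved that $D(f)=O(Q(f)^6)$. Using the sensitivity theorem of \citet{huang}, \citet{abkrt} lowered the exponent to four, which is optimal \citep{pointer,openai}. Superpolynomial quantum speedups therefore require a \emph{promise}, that is, a restriction of the input to a proper subset of all strings.

It is natural to ask which promises suffice. Those behind the familiar exponential speedups, such as periodicity, constrain the arrangement of the input. A promise that constrains only the multiset of symbols is called \emph{symmetric}. The function itself may still depend on the arrangement in any way. Functions on symmetric promises thus include both the total functions and the permutation-invariant partial functions, the two main classes for which large speedups have been ruled out. We determine the exponent of the largest speedup in this common generalization. Three examples describe its scope.

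\subsection{Related literature and canonical examples}

\begin{example}[\emph{Fixed composition}]\label{eg:orbit}
Suppose the input is a rearrangement of a known string. This covers permutations, Hamming slices, and multislices. \citet{bendavid} introduced the study of these promises and proved that $D(f)=O(Q(f)^{12})$. \citet{dafni} related many complexity measures on the symmetric group and similar domains, and \citet{byramji} studied query complexity on slices. The decision trees that \citet{dafni} use on the symmetric group may also ask where a given symbol is located. Such inverse queries are not available here.
\end{example}

\begin{example}[\emph{Unknown composition}]\label{eg:union}
Suppose the multiset of symbols is only known to belong to some family. For a constant alphabet size $M$, \citet{bendavid} proved that $R(f)=O(Q(f)^{12(M-1)})$, and he left open the case of growing alphabets. More is known when $f$ is itself invariant. \citet{aa} obtained a polynomial relation for functions invariant under permutations of both coordinates and symbols, and \citet{chailloux} obtained a cubic relation from invariance under the coordinates alone. Recently, \citet{hlyz} studied the optimal separation for invariant functions through simulators that read a random sample, and \citet{amidi} showed that the optimal exponents for invariant problems are even integers. A random sample cannot replace an adaptive algorithm once invariance is dropped, since $f$ may depend on a single coordinate whose address is written elsewhere in the input.
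\end{example}

\begin{example}[\emph{Graph promises}]\label{eg:graph}
Suppose the input is the adjacency matrix of a graph from a class closed under isomorphism, such as the planar graphs, the regular graphs, or the copies of one graph. \citet{bcgkpw} proved that $R(f)=O(Q(f)^6)$ if $f$ is a graph property. Their theorem does not apply to functions that depend on the vertex labels in an arbitrary way.
\end{example}

\subsection{Our contributions}
We obtain three results. First, we prove that $D(f)=O(Q(f)^4)$ for every function on a promise of fixed composition (Theorem~\ref{thm:det}). The main tool is a \emph{witness}, a set of disjoint transpositions whose inclusion--exclusion contrast is nonzero however the other symbols are arranged. Witnesses are small, they attract quantum query weight, and they can be chosen to be nested along any sequence of classical queries.

Second, we prove that $R(f)=O(Q(f)^4\log Q(f))$ on every symmetric promise (Theorem~\ref{thm:rand}). The implied constant depends on neither the input length nor the alphabet. This answers the question in Example~\ref{eg:union}. Known separations for total functions show that neither exponent can be reduced (Corollary~\ref{cor:tight}).

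Third, we extend the randomized bound to arrays whose indices are relabeled simultaneously (Theorem~\ref{thm:array}). In particular, every function on an isomorphism-closed class of graphs can be evaluated from the subgraph induced on $O(Q(f)^4\log Q(f))$ adaptively chosen vertices.

Section~\ref{sec:setup} fixes notation and Section~\ref{sec:witness} introduces witnesses. Sections~\ref{sec:det} and~\ref{sec:rand} give the two classical algorithms, Section~\ref{sec:array} treats graphs and hypergraphs, and Section~\ref{sec:end} lists what remains open. The Supplementary Material contains the proofs.

\section{Setup and notation}\label{sec:setup}

To treat strings and graphs together, fix an integer $p\geq1$. An \emph{array of order $p$} is a map $x:[n]^p\to\mathbb Z_M$. Strings have order one and adjacency matrices have order two. For any map $g:[n]\to[n]$, not necessarily injective, put
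\[
(x\circ g)(i_1,\ldots,i_p)=x(g(i_1),\ldots,g(i_p)).
\]
A set $X$ of arrays is a \emph{symmetric promise} if $x\circ\pi\in X$ whenever $x\in X$ and $\pi$ is a permutation. Throughout, $f:X\to\{0,1\}$ is nonconstant, $X$ is symmetric, and implied constants depend only on $p$. Bounded error means error at most $1/3$. A factor $\log Q(f)$ is read as $\log(2Q(f))$.

Fix an optimal quantum algorithm for $f$, with $T=Q(f)$ queries and state space $\calH$. The oracle of an array $z$ acts by $O_z\ket{\iota,a,u}=\ket{\iota,a+z(\iota),u}$, where $\iota\in[n]^p$. The states of the algorithm are
\[
\psi_0(z)=\psi_0,\qquad \psi_{t+1}(z)=V_{t+1}O_z\psi_t(z)\quad(0\leq t<T),
\]
for fixed unitaries $V_t$. These states are defined for every array $z$, including arrays outside $X$.

For $B\subseteq[n]$, let $P_B$ project onto the queries $\iota$ that have a coordinate in $B$. The \emph{query weights} are
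\[
w_z(i)=\sum_{t<T}\norm{P_{\{i\}}\psi_t(z)}^2,\qquad w_z(B)=\sum_{i\in B}w_z(i).
\]
They satisfy $w_z([n])\leq pT$. If $z$ and $z'$ agree at all $\iota$ with no coordinate in $B$, the hybrid argument of \citet{bbbv} gives
\begin{equation}\label{eq:hybrid}
\norm{\psi_T(z)-\psi_T(z')}\leq2\sum_{t<T}\norm{P_B\psi_t(z)}\leq2\sqrt{T\,w_z(B)}.
\end{equation}
We also use the theorem of \citet{abkrt} that every total Boolean function $h$ on a cube satisfies
\begin{equation}\label{eq:degree}
\deg(h)=O(Q(h)^2),
\end{equation}
where $\deg(h)$ is the degree of its real multilinear polynomial.

In the analysis we fix the true input $x\in X$ and write $F(\pi)=f(x\circ\pi)$. Symmetry of the promise ensures that $F$ is defined on all permutations. For $S\subseteq[n]$, let $G_S$ be the group of permutations that fix $S$ pointwise, and put
\[
N=[n]\setminus S,\qquad m=|N|.
\]
The classical algorithms will enlarge $S$ until $F$ is constant on $G_S$. That constant is $f(x)$, because $G_S$ contains the identity.

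\section{Where must a quantum algorithm look?}\label{sec:witness}

\subsection{Introductory examples}

\begin{example}\label{eg:cube}
Let $h$ be a total function on a cube, and let $B$ be the set of variables in a monomial of largest degree. The alternating sum of $h$ over the settings of $B$ is a nonzero constant. Hence, at every input, the value of $h$ can be changed inside $B$. Repeatedly querying such sets produces disjoint sensitive blocks at the true input, so $D(h)$ is at most the degree times the block sensitivity \citep{midrijanis}. The quartic bound for total functions follows from this inequality.
\end{example}

\begin{example}\label{eg:invert}
Let $n$ be even, let the inputs be the permutations of $[n]$, and let $f(x)=1$ if the symbol $1$ lies in the first half. This function has degree one. Its block sensitivity is also one, because every sensitive block contains the position of the symbol $1$. Nevertheless, $D(f)=n/2$. The argument of Example~\ref{eg:cube} fails because a symbol can be placed in a block only by removing it from somewhere else.

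A quantum algorithm, however, does not know where that symbol lies. Until it finds the symbol, it behaves as if the symbol could be in any block. We will make this observation quantitative for a random arrangement of the unread symbols.
\end{example}

\subsection{Definition and properties of witnesses}

A \emph{switch} $(i,j;a,b)$ consists of two distinct positions $i,j\in[n]$ and two distinct images $a,b\in[n]$. In state $0$ it sends $i\mapsto a$ and $j\mapsto b$. In state $1$ it sends $i\mapsto b$ and $j\mapsto a$. A \emph{frame outside $S$} is a nonempty set $\Delta$ of switches whose positions are distinct elements of $N$ and whose images are distinct elements of $N$. Write $B=B(\Delta)$ for its set of positions and $U=U(\Delta)$ for its set of images.

A \emph{background} is a bijection $\gamma:[n]\setminus B\to[n]\setminus U$ that fixes $S$ pointwise. A background and a state vector $e\in\{0,1\}^\Delta$ together determine a permutation $\pi_{\gamma,e}\in G_S$.

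\begin{definition}
A frame $\Delta$ outside $S$ is a \emph{witness for $S$} if its contrast
\begin{equation}\label{eq:contrast}
\sum_{e\in\{0,1\}^\Delta}(-1)^{|e|}F(\pi_{\gamma,e})
\end{equation}
is nonzero for every background $\gamma$.
\end{definition}

Witnesses take the place of the monomials in Example~\ref{eg:cube}. Contrasts over disjoint transpositions also underlie the pseudo-characters with which \citet{dafni} reduce questions on the symmetric group to questions on a cube. The additional property that we need is nesting.

\begin{proposition}[\emph{Nested witnesses}]\label{prop:nested}
There is an integer $L=O(T^2)$, depending only on $T$ and $p$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every witness has at most $L$ positions.
\item If $S_0\subseteq\cdots\subseteq S_r$ and $F$ is nonconstant on $G_{S_r}$, then there are frames $\Delta_0\supseteq\cdots\supseteq\Delta_r$ such that $\Delta_t$ is a witness for $S_t$ for every $t$.
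\end{enumerate}
\end{proposition}

The family in (ii) is built backward from the last set. An algorithm cannot know it in advance, and we use it only in the analysis. The remaining parameters are
\begin{equation}\label{eq:parameters}
k=2\cdot10^6p^2T^2,\qquad s=p(T+1),\qquad m_0=\max\{L+2304pT^2L,\;ks\}=O(T^4).
\end{equation}
Define the averaged query weights
\[
\overline w_S(i)=\E_{\pi\in G_S}\,w_{x\circ\pi}(i),
\]
where $\pi$ is uniform.

\begin{proposition}[\emph{Witnesses attract query weight}]\label{prop:weight}
If $m\geq m_0$ and $B$ is the set of positions of a witness for $S$, then $\overline w_S(B)\geq1/(256T)$.
\end{proposition}

The threshold $m_0$ has a simple origin. A witness uses $O(T^2)$ images, and $T$ quantum queries are unlikely to notice a change at that many random places among a large multiple of $T^4$. When fewer than $m_0$ positions remain, a classical algorithm can afford to read all of them.

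\section{Promises of fixed composition}\label{sec:det}

Let $p=1$ and suppose that $X$ is a single orbit. For uniform $\pi\in G_S$, the string $x\circ\pi$ is uniform among the members of $X$ that agree with $x$ on $S$. An algorithm that has read $S$ can therefore compute $\overline w_S$ without further queries.

\begin{procedure}\label{alg:det}
Start with $S=\emptyset$ and give each position a counter equal to zero. While $m\geq m_0$ and the answers do not determine $f(x)$, perform the following round.
\begin{enumerate}[nosep]
\item Add $256T\,\overline w_S(i)$ to the counter of every $i\notin S$.
\item Query each $i\notin S$ whose counter is at least one, and add it to $S$.
\end{enumerate}
If $f(x)$ is still undetermined when the loop ends, query the remaining positions.
\end{procedure}

\begin{theorem}\label{thm:det}
Let $X$ be the set of rearrangements of a string over any finite alphabet. Every $f:X\to\{0,1\}$ satisfies
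\[
D(f)=O(Q(f)^4).
\]
\end{theorem}

The counters follow the primal--dual rule for hitting sets \citep{bye}. Each round adds $O(T^2)$ to the counters in total, and at least one unit goes to the current witness. All the witnesses lie in one set of $O(T^2)$ positions, and this bounds the number of rounds. The argument does not require disjoint sensitive blocks, so it avoids the obstacle in Example~\ref{eg:invert}.

\section{Arbitrary symmetric promises}\label{sec:rand}

When the composition is unknown, randomness is necessary. For instance, distinguishing Hamming weight $0$ from Hamming weight $n/2$ has constant quantum complexity and linear deterministic complexity \citep{bendavid}. Moreover, $\overline w_S$ now depends on unread data. We replace it by weights computed from a fresh sample of $k=O(T^2)$ points. The construction is stated for every order $p$.

\subsection{Query weights from a sample}

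Let $K\subseteq N$ have size $k$. A \emph{database} is an injective partial map $d$ from $N$ to $K$, and the databases index an orthonormal basis. For $i\in N\setminus\dom d$ and $|d|<k$, put
\[
\ket{d,+_i}=(k-|d|)^{-1/2}\sum_{v\in K\setminus\im d}\ket{d\cup\{i\mapsto v\}}.
\]
Let $C_i$ be the unitary that exchanges $\ket d$ with $\ket{d,+_i}$ for all such $d$ and fixes the orthogonal complement of these vectors. For $E\subseteq N$, let $C_E$ apply the $C_i$ with $i\in E$ in increasing order.

For a query $\iota=(i_1,\ldots,i_p)$, let $E$ be the set of its coordinates that lie in $N$. If $E\subseteq\dom d$, the unitary $\mathsf R_\iota$ adds $x(d(i_1),\ldots,d(i_p))$ to the answer register, where $d(j)$ means $j$ for $j\in S$. On other databases it acts as the identity. The \emph{sampled oracle} $\widehat O$ acts on queries $\iota$ as $C_E^{-1}\mathsf R_\iota C_E$. Define
\[
\widehat\psi_0=\ket\emptyset\otimes\psi_0,\qquad
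\widehat\psi_{t+1}=V_{t+1}\widehat O\widehat\psi_t,\qquad
\widehat w_{S,K}(i)=\sum_{t<T}\norm{P_{\{i\}}\widehat\psi_t}^2 .
\]
These objects depend only on the entries of $x$ in $(S\cup K)^p$. A classical algorithm that has read those entries can compute them. As before, $\widehat w_{S,K}([n])\leq pT$.

\begin{proposition}[\emph{Sampled weights}]\label{prop:sample}
Suppose $m\geq m_0$, and let $K$ be a uniform $k$-subset of $N$.
\begin{enumerate}[label=(\roman*)]
\item For the position set $B$ of any fixed witness for $S$,
\[
\Pr\{\widehat w_{S,K}(B)\geq10^{-4}/T\}\geq1/2 .
\]
\item If $F$ is constant on $G_S$, then measuring the output of $\widehat\psi_T$ gives $f(x)$ with probability at least $0.65$, over $K$ and the measurement.
\end{enumerate}
\end{proposition}

\begin{remark}[\emph{Relation to compressed oracles}]
The operators $C_i$ are the injective form of the compression of \citet{zhandry}, with the range restricted to $K$. Compressed oracles for permutations were developed by \citet{rosmanis}, \citet{unruh}, and \citet{cm}. The last of these papers and \citet{pengwu} compare real and compressed queries through approximate intertwining maps, as we do in Lemma~\ref{lem:intertwine}. Part (ii) is a sample simulation of the kind studied by \citet{hlyz}, and we claim no novelty for it. Part (i) does not follow from a bound on the simulation error, because it concerns a $1/T^2$ fraction of the total query weight while that error is a constant.
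\end{remark}

\subsection{The randomized algorithm}

To \emph{inspect} a set of points means to query every entry whose coordinates all lie among the points inspected so far. For strings, this costs one query per point.

\begin{procedure}\label{alg:rand}
Start with $S=\emptyset$, and let $r=\lceil CL\log(2T)\rceil$ for a sufficiently large constant $C$. If $m<m_0$ at any time, inspect all remaining points and return $f(x)$. Otherwise, perform the following round $r$ times.
\begin{enumerate}[nosep]
\item Inspect a fresh uniform $k$-subset $K$ of $N$, and compute $\widehat w_{S,K}$.
\item Make $pT^2$ independent draws. Each returns $i\in N$ with probability $\widehat w_{S,K}(i)/(pT)$, and returns nothing with the remaining probability.
\item Inspect the points drawn and add them to $S$.
\end{enumerate}
Finally, inspect one more fresh set $K$ and return a sample from the output distribution of $\widehat\psi_T$.
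\end{procedure}

\begin{theorem}\label{thm:rand}
Let $X$ be a symmetric promise on strings over any finite alphabet. Every $f:X\to\{0,1\}$ satisfies
\[
R(f)=O(Q(f)^4\log Q(f)).
\]
\end{theorem}

The nested witnesses depend on the random choices of the algorithm, whereas Proposition~\ref{prop:sample} concerns a fixed witness. The logarithm pays for a union bound that handles this dependence.

\begin{corollary}[\emph{Optimal exponents}]\label{cor:tight}
Neither Theorem~\ref{thm:det} nor Theorem~\ref{thm:rand} remains true with four replaced by a smaller exponent. This holds already for the middle Hamming slice and for the set of permutations.
\end{corollary}

\section{Generalization to graphs and hypergraphs}\label{sec:array}

Algorithm~\ref{alg:rand} uses the array only through the entries induced on the inspected points. Its analysis therefore applies to every fixed order.

\begin{theorem}\label{thm:array}
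Let $X$ be a symmetric promise on arrays of fixed order $p$. Every $f:X\to\{0,1\}$ has a bounded-error randomized algorithm that inspects $O(Q(f)^4\log Q(f))$ points. Consequently,
\[
R(f)=O\bigl(Q(f)^{4p}\log^pQ(f)\bigr).
\]
\end{theorem}

For the promises in Example~\ref{eg:graph}, this gives $R(f)=O(Q(f)^8\log^2Q(f))$, whether or not $f$ is a graph property. The case of general $p$ covers $p$-uniform hypergraphs. The exponent four in the number of inspected points is optimal for each $p$, as one sees by writing the strings of Corollary~\ref{cor:tight} on the diagonal of an otherwise zero array. The matrix model matters here, since graph property testing admits exponential speedups with adjacency lists \citep{bcgkpw}.

\section{Concluding remark}\label{sec:end}

Symmetric promises on strings allow the same largest exponent of quantum speedup as having no promise, however large the alphabet is. Two finer questions remain. We do not know whether the logarithm in Theorem~\ref{thm:rand} can be removed. For $p\geq2$, we have determined the exponent for the number of inspected points, but we do not claim that the exponent $4p$ for the number of entries is optimal.

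\clearpage
\appendix
\begin{center}{\large\bfseries Supplementary Material}\end{center}

\section{Proofs of the Theorems, Propositions, and Corollary}

Four lemmas precede the main proofs. They concern a fixed set $S$ with $m\geq m_0$. The first shows that the final state can be changed by rewriting a random input only on a witness, provided that we allow arrays outside the promise. It uses Proposition~\ref{prop:nested}(i), whose proof needs none of the lemmas.

\begin{lemma}\label{lem:rewrite}
Let $B$ be the position set of a witness for $S$. For each $\pi\in G_S$ there are maps $g^0_\pi,g^1_\pi:[n]\to[n]$, both equal to $\pi$ outside $B$, such that
\[
\E_{\pi\in G_S}\norm{\psi_T(x\circ g^0_\pi)-\psi_T(x\circ g^1_\pi)}\geq1/4 .
\]
\end{lemma}

\begin{proof}
Let $U$ be the image set of the witness. For uniform $\pi\in G_S$, put
\[
Z=\{j\in N\setminus B:\pi(j)\in U\}.
\]
Then $|Z|=|\pi(B)\setminus U|\leq L$. Choose a uniform bijection $\omega:Z\to\pi(B)\setminus U$. Define $\gamma$ on $[n]\setminus B$ to be $\omega$ on $Z$ and $\pi$ elsewhere. This map is a background.

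We first bound the conditional probability that a point belongs to $Z$. Let $\sigma$ permute $N\setminus B$ and let $\tau$ permute $N\setminus U$, each fixing all other points. The substitution $(\pi,\omega)\mapsto(\tau\pi\sigma^{-1},\tau\omega\sigma^{-1})$ preserves the joint law and sends $(\gamma,Z)$ to $(\tau\gamma\sigma^{-1},\sigma Z)$. For a given background $\gamma_0$, take $\tau=\gamma_0\sigma\gamma_0^{-1}$ on $N\setminus U$. It follows that the law of $Z$ given $\gamma=\gamma_0$ is invariant under every $\sigma$. Hence
\begin{equation}\label{eq:hidden}
\Pr(j\in Z\mid\gamma)\leq L/(m-L)\qquad(j\in[n]).
\end{equation}

The contrast at $\gamma$ is nonzero, so there are states $e^0,e^1$, chosen as functions of $\gamma$, with $F(\pi_{\gamma,e^b})=b$. The acceptance probabilities on the two arrays $y^b=x\circ\pi_{\gamma,e^b}$ differ by at least $1/3$. Therefore $\norm{\psi_T(y^0)-\psi_T(y^1)}\geq1/3$.

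Let $g^b$ equal $\pi_{\gamma,e^b}$ on $B$ and $\pi$ outside $B$. It differs from $\pi_{\gamma,e^b}$ only on $Z$. Since $y^b$ is determined by $\gamma$, equations \eqref{eq:hybrid}, \eqref{eq:hidden}, and \eqref{eq:parameters} give
\[
\E\norm{\psi_T(x\circ g^b)-\psi_T(y^b)}
\leq2\sqrt{T\,\E\,w_{y^b}(Z)}
\leq2\sqrt{\frac{pT^2L}{m-L}}\leq\frac1{24}.
\]
Thus the expected distance between $\psi_T(x\circ g^0)$ and $\psi_T(x\circ g^1)$ is at least $1/3-1/12=1/4$. For each $\pi$, fix an $\omega$ that maximizes this distance.
\end{proof}

The next two lemmas concern functions $\phi:G_S\to\calH$, with $\norm\phi^2=\E_\pi\norm{\phi(\pi)}^2$. For $I\subseteq N$, let $\M_I$ denote conditional expectation given $\pi|_I$. We use the branching rule and the hook length formula for the symmetric group; see \citet{sagan}.

Let $E\subseteq N$ with $|E|\leq p$. The group $\Sym(N\setminus E)$ acts on functions by right translation. A function has \emph{$E$-level $t$} if it lies in the sum of the isotypic components whose partitions have exactly $t$ boxes below the first row. ``Level at most $t$'' refers to the sum of the levels $0,\ldots,t$, and we omit $E$ when it is empty.

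The level projections for $E$ come from central elements of the group algebra, so they commute with those for $E\cup\{i\}$. By the branching rule, a function of $E$-level $t$ is therefore an orthogonal sum
\begin{equation}\label{eq:branch}
\phi'_t+\phi''_t,
\end{equation}
where both terms have $E$-level $t$ and their $(E\cup\{i\})$-levels are $t$ and $t-1$, respectively. In particular, level at most $t$ implies $E$-level at most $t$, and $E$-level at most $t$ implies level at most $t+|E|$. Put $\delta=8/k$.

\begin{lemma}\label{lem:frame}
Let $\phi$ have $E$-level $t$. Then $\M_{E\cup I}\phi=0$ whenever $I\subseteq N\setminus E$ and $|I|<t$. If $t\leq s$, then
\[
\norm\phi^2\leq\sum_{I\subseteq N\setminus E,\;|I|=t}\norm{\M_{E\cup I}\phi}^2\leq(1+\delta)\norm\phi^2 .
\]
\end{lemma}

\begin{proof}
It suffices to treat scalar functions and to fix $\pi|_E$. The function space is then the regular representation of a symmetric group of degree $m'=m-|E|$. The operator $\M_{E\cup I}$ projects onto the vectors fixed by the right action of $\Sym(N\setminus(E\cup I))$.

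Let $\lambda=(m'-t,\mu)$, where $\mu$ is a partition of $t$, and let $d_\lambda,d_\mu$ be the dimensions of the corresponding irreducible representations. By the branching rule, the fixed space in the representation $\lambda$ has dimension zero if $|I|<t$, and dimension $d_\mu$ if $|I|=t$. This proves the first assertion.

The operator $\sum_{|I|=t}\M_{E\cup I}$ commutes with left and right translations. It is therefore a scalar $\kappa_\lambda$ on the $\lambda$-isotypic component, which has dimension $d_\lambda^2$. Taking traces and applying the hook length formula gives
\[
\kappa_\lambda=\binom{m'}t\frac{d_\mu}{d_\lambda}
=\prod_{j=1}^{t}\Bigl(1+\frac{\mu'_j}{m'-t-j+1}\Bigr),
\]
where the column lengths $\mu'_j$ sum to $t$. Since $m'\geq m/2$ and $m\geq ks$,
\[
1\leq\kappa_\lambda\leq\exp\{t/(m'-2t)\}\leq1+4t/m'\leq1+\delta .\qedhere
\]
\end{proof}

For $\phi$ of $E$-level at most $s$ and $I\subseteq N\setminus E$, let $\phi^E_I$ be the result of applying $\M_{E\cup I}$ to the component of $\phi$ of $E$-level $|I|$. It is a function of $\pi|_{E\cup I}$. The third lemma describes how these functions change when a point is added to $E$.

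\begin{lemma}\label{lem:step}
Let $|E|<p$, let $i\in N\setminus E$, and write $E'=E\cup\{i\}$. If $\phi$ has $E$-level at most $s$, then
\[
\sum_{I\subseteq N\setminus E'}\norm{\phi^{E'}_I-\phi^E_I-\phi^E_{I\cup\{i\}}}^2\leq\delta\norm\phi^2 .
\]
\end{lemma}

\begin{proof}
Decompose each $E$-level of $\phi$ as in \eqref{eq:branch}. For $I\subseteq N\setminus E'$ with $|I|=t$,
\[
\phi^{E'}_I=\M_{E'\cup I}(\phi'_t+\phi''_{t+1}),\qquad
\phi^E_I=\M_{E\cup I}(\phi'_t+\phi''_t),\qquad
\phi^E_{I\cup\{i\}}=\M_{E'\cup I}\phi''_{t+1}.
\]
The last identity uses $\M_{E'\cup I}\phi'_{t+1}=0$, from Lemma~\ref{lem:frame}. The difference in the statement is thus $(\M_{E'\cup I}-\M_{E\cup I})\phi'_t-\M_{E\cup I}\phi''_t$. Its squared norm is
\begin{equation}\label{eq:three}
\norm{\M_{E'\cup I}\phi'_t}^2-\norm{\M_{E\cup I}\phi'_t}^2+\norm{\M_{E\cup I}\phi''_t}^2 .
\end{equation}

We sum the three squared norms over the $t$-subsets $I$ of $N\setminus E'$. By Lemma~\ref{lem:frame} for $E'$, the first sum is at most $(1+\delta)\norm{\phi'_t}^2$. The second is at least $\norm{\phi'_t}^2$, by Lemma~\ref{lem:frame} for $E$, because the omitted $t$-subsets contain $i$ and contribute zero.

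For the third, the sum over all $t$-subsets of $N\setminus E$ is at most $(1+\delta)\norm{\phi''_t}^2$. The subsets containing $i$ contribute at least $\norm{\phi''_t}^2$, by Lemma~\ref{lem:frame} for $E'$ at level $t-1$. Hence the sum of \eqref{eq:three} is at most $\delta(\norm{\phi'_t}^2+\norm{\phi''_t}^2)$. Summing over $t$ completes the proof.
\end{proof}

We now compare the sampled oracle with the true oracle $(O\phi)(\pi)=O_{x\circ\pi}\phi(\pi)$. Regard a state of the sampled simulation as a function of $K$, and average its squared norm over $K$. For $\phi$ of $E$-level at most $s$, define
\[
(J_E\phi)(K)=\sum_{\substack{I\subseteq N\setminus E\\|I|\leq s}}\;\sum_{d:\,\dom d=E\cup I}(k)_{|d|}^{-1/2}\,\ket d\otimes\phi^E_I(d),
\]
where $(k)_j=k(k-1)\cdots(k-j+1)$, and write $J=J_\emptyset$. A uniform injection of $E\cup I$ into a uniform $K$ has the same law as $\pi|_{E\cup I}$. Lemma~\ref{lem:frame} therefore gives
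\begin{equation}\label{eq:isometry}
\norm\phi^2\leq\norm{J_E\phi}^2=\sum_I\norm{\phi^E_I}^2\leq(1+\delta)\norm\phi^2 .
\end{equation}
These maps commute with every operator that acts only on $\calH$.

\begin{lemma}\label{lem:intertwine}
The operators $O^{\pm1}$ raise the level by at most $p$. If $\phi$ has level at most $pT$, then
\[
\norm{\widehat O^{\pm1}J\phi-JO^{\pm1}\phi}\leq\frac{\norm\phi}{100T}.
\]
\end{lemma}

\begin{proof}
We first show that, in the setting of Lemma~\ref{lem:step},
\begin{equation}\label{eq:open}
\norm{C_iJ_E\phi-J_{E'}\phi}\leq2\sqrt\delta\,\norm\phi .
\end{equation}
Fix $I\subseteq N\setminus E'$ with $|I|\leq s$, and a database $d$ with domain $E\cup I$. Put $j=|d|\leq k/2$, and abbreviate $d\cup\{i\mapsto v\}$ to $d_v$. Let $a=\phi^E_I(d)$ and $b_v=\phi^E_{I\cup\{i\}}(d_v)$, and let $\bar b$ be the mean of $b_v$ over $v\in K\setminus\im d$. The span of $\ket d$ and the $\ket{d_v}$ is invariant under $C_i$. The component of $J_E\phi$ in this span is
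\[
(k)_j^{-1/2}\ket d\otimes a+(k)_{j+1}^{-1/2}\sum_v\ket{d_v}\otimes b_v,
\]
and $C_i$ maps it to
\[
(k)_{j+1}^{-1/2}\sum_v\ket{d_v}\otimes(a+b_v)
+(k)_j^{-1/2}\bigl(\ket d-\ket{d,+_i}\bigr)\otimes\bar b .
\]
Summed over $I$ and $d$, the first terms are within $\sqrt\delta\norm\phi$ of $J_{E'}\phi$, by Lemma~\ref{lem:step}.

For the second terms, Lemma~\ref{lem:frame} gives $\M_{E\cup I}\phi^E_{I\cup\{i\}}=0$. Thus $b_v$ has mean zero over $v\in N\setminus\im d$. Given $d$, the set $K\setminus\im d$ is a uniform sample of size $k-j$ from this population, drawn without replacement. Consequently $\E\norm{\bar b}^2\leq\norm{\phi^E_{I\cup\{i\}}}^2/(k-j)$, where $d$ is also averaged. By \eqref{eq:isometry}, the total squared norm of the second terms is at most $4(1+\delta)\norm\phi^2/k\leq\delta\norm\phi^2$. This proves \eqref{eq:open}.

Both oracles are block diagonal in $\iota$, so we may fix $\iota$. Let $E$ be the set of its coordinates in $N$. On this block, $O$ is multiplication by a unitary that depends only on $\pi|_E$. It commutes with the action of $\Sym(N\setminus E)$ and with each $\M_{E\cup I}$. Hence it preserves $E$-levels, it raises the level by at most $p$, and
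\[
\mathsf R_\iota^{\pm1}J_E=J_EO^{\pm1}.
\]
Iterating \eqref{eq:open} shows that $\norm{C_EJ\theta-J_E\theta}\leq2p\sqrt\delta\norm\theta$ whenever $\theta$ has level at most $s$. Apply this with $\theta=\phi$ and with $\theta=O^{\pm1}\phi$. We obtain
\[
\norm{\widehat O^{\pm1}J\phi-JO^{\pm1}\phi}
=\norm{\mathsf R_\iota^{\pm1}C_EJ\phi-C_EJO^{\pm1}\phi}
\leq4p\sqrt\delta\,\norm\phi=\frac{0.008}{T}\norm\phi .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nested}}
\begin{proof}
Call a frame outside $S$ \emph{active for $S$} if its contrast is nonzero for at least one background $\gamma$. For such a background, consider the total Boolean function $h(e)=F(\pi_{\gamma,e})$. Up to sign, \eqref{eq:contrast} is the coefficient of the product of all its variables. Thus $\deg(h)=|\Delta|$. An entry of $x\circ\pi_{\gamma,e}$ depends on at most $p$ bits of $e$, whose indices are determined by the query. Computing and uncomputing these bits gives $Q(h)\leq2pT$. By \eqref{eq:degree}, $|B(\Delta)|=2|\Delta|=O(T^2)$, which proves (i).

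Next, every active frame is contained in a witness for the same set $S$. Extend it to a frame $\Delta$ that is maximal under inclusion among those active for $S$. Suppose that the contrast of $\Delta$ is not constant in the background. The backgrounds are connected by exchanges of two images. Hence some background $\gamma$ has a different contrast from the one obtained by exchanging the images of two points $i,j\in N\setminus B(\Delta)$. Adding the switch $(i,j;\gamma(i),\gamma(j))$ produces a frame whose contrast, at the restriction of $\gamma$, is this nonzero difference. That contradicts maximality. The contrast of $\Delta$ is therefore a nonzero constant, and $\Delta$ is a witness.

If $F$ is nonconstant on $G_{S_r}$, it differs on two permutations related by one exchange. This gives an active frame with one switch, and hence a witness $\Delta_r$. A witness for $S_{t+1}$ is active for $S_t$, so it is contained in a witness for $S_t$. Backward induction proves (ii).
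\end{proof}

\subsection{Proof of Proposition~\ref{prop:weight}}
\begin{proof}
The maps in Lemma~\ref{lem:rewrite} agree with $\pi$ outside $B$. Applying \eqref{eq:hybrid} twice with $z=x\circ\pi$ gives
\[
1/4\leq4\,\E_\pi\sqrt{T\,w_{x\circ\pi}(B)}\leq4\sqrt{T\,\overline w_S(B)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}
\begin{proof}
Suppose Algorithm~\ref{alg:det} performs $2L$ rounds, and let $S_0\subseteq\cdots\subseteq S_{2L-1}$ be the sets read before them. Proposition~\ref{prop:nested} gives witnesses with position sets $B_0\supseteq\cdots\supseteq B_{2L-1}$, where $|B_0|\leq L$ and $B_t\cap S_t=\emptyset$. By Proposition~\ref{prop:weight}, round $t$ adds at least one unit in total to the counters in $B_t$.

At most $L$ rounds query a member of their set $B_t$, since each such round reads a new member of $B_0$. In every other round, all counters in $B_t$ remain below one. Each position of $B_0$ therefore receives less than one unit in total from those other rounds in which it belongs to $B_t$. There are consequently fewer than $L$ other rounds, a contradiction.

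The loop thus has fewer than $2L$ rounds. Each adds at most $256T^2$ to the counters, and each query in the loop requires a counter of at least one. The algorithm makes at most $512LT^2+m_0=O(T^4)$ queries, after which $f(x)$ is determined.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sample}}
\begin{proof}
We start with (ii). Let $\Psi_t(\pi)=\psi_t(x\circ\pi)$. This function has level at most $pt$, and $J\Psi_0=\widehat\psi_0$. Applying Lemma~\ref{lem:intertwine} at each query gives $\norm{\widehat\psi_T-J\Psi_T}\leq1/100$. Let $P$ project onto the output $f(x)$. If $F$ is constant on $G_S$, then $\norm{P\Psi_T}^2\geq2/3$. By \eqref{eq:isometry},
\[
\norm{P\widehat\psi_T}\geq\norm{JP\Psi_T}-1/100\geq\sqrt{2/3}-1/100>\sqrt{0.65}.
\]

For (i), regard $J$ as a map on the functions of level at most $s$. Its adjoint satisfies $\norm{J^*}\leq2$. Since $J$ maps level $t$ to databases of size $t$, the adjoint maps states with databases of size at most $t$ to functions of level at most $t$.

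Let $\xi$ be supported on databases of size at most $p(T-1)$. A sampled query changes a database at no more than $p$ positions. Hence both $J^*\widehat O\xi$ and $OJ^*\xi$ have level at most $pT$. For every $\phi$ of level at most $pT$,
\[
\langle\phi,\;J^*\widehat O\xi-OJ^*\xi\rangle
=\langle\widehat O^{-1}J\phi-JO^{-1}\phi,\;\xi\rangle .
\]
Lemma~\ref{lem:intertwine} therefore implies
\begin{equation}\label{eq:adjoint}
\norm{J^*\widehat O\xi-OJ^*\xi}\leq\norm\xi/(100T).
\end{equation}

Let $\calK$ be the set of samples with $\widehat w_{S,K}(B)<10^{-4}/T$, and let $\alpha=\Pr(K\in\calK)$. Restrict the simulation to these samples by putting
\[
\xi_t=\mathbf 1_{\calK}\widehat\psi_t,\qquad\phi_t=J^*\xi_t .
\]
Then $\norm{\xi_t}=\sqrt\alpha$ and $\xi_{t+1}=V_{t+1}\widehat O\xi_t$. The databases in $\xi_t$ have size at most $pt$. Since the empty-database component of $J\phi$ is $\E_\pi\phi(\pi)$, the function $\phi_0$ is the constant $\alpha\psi_0$. By Cauchy--Schwarz and the definition of $\calK$,
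\begin{equation}\label{eq:small}
\sum_{t<T}\norm{P_B\phi_t}\leq2\sum_{t<T}\norm{P_B\xi_t}
\leq2\sqrt{T\,\E[\mathbf 1_{\calK}\widehat w_{S,K}(B)]}\leq\frac{\sqrt\alpha}{50}.
\end{equation}

For $b\in\{0,1\}$, let $\chi^b_t(\pi)=\psi_t(x\circ g^b_\pi)$, with the maps from Lemma~\ref{lem:rewrite}. The corresponding oracle $O^b$ is a unitary on functions of $\pi$, and $O-O^b=(O-O^b)P_B$. No bound on the level of $\chi^b_t$ is needed. By \eqref{eq:adjoint},
\[
\norm{\phi_{t+1}-\alpha\chi^b_{t+1}}
=\norm{J^*\widehat O\xi_t-\alpha O^b\chi^b_t}
\leq\frac{\sqrt\alpha}{100T}+2\norm{P_B\phi_t}+\norm{\phi_t-\alpha\chi^b_t}.
\]
Summing and using \eqref{eq:small} gives $\norm{\phi_T-\alpha\chi^b_T}\leq\sqrt\alpha/20$ for both values of $b$. On the other hand, Lemma~\ref{lem:rewrite} gives $\norm{\chi^0_T-\chi^1_T}\geq1/4$. Thus $\alpha/4\leq\sqrt\alpha/10$, and $\alpha\leq0.16<1/2$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:rand} and~\ref{thm:array}}
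\begin{proof}
Algorithm~\ref{alg:rand} inspects at most $(r+1)(k+pT^2)+m_0=O(T^4\log(2T))$ points. It is correct if it stops because $m<m_0$. Let $\mathcal B$ be the event that it does not stop in this way and that $F$ is still nonconstant on $G_S$ after the $r$ rounds. We show that $\Pr(\mathcal B)\leq1/100$.

Let $A_t$ be the set drawn in round $t$, for $0\leq t<r$, so that $S_{t+1}=S_t\cup A_t$. After an early stop, put $A_t=\emptyset$. Write $\nu_t$ for the conditional law of $A_t$ given the previous rounds. Put $c=2\cdot10^{-5}$. If round $t$ is performed, Proposition~\ref{prop:sample}(i) shows that the position set $B$ of every witness for $S_t$ satisfies
\begin{equation}\label{eq:hit}
\nu_t\{A:A\cap B\neq\emptyset\}\geq\tfrac12\bigl(1-e^{-10^{-4}}\bigr)\geq2c .
\end{equation}
Define the set of likely points by
\[
\Lambda_t=\{i:\nu_t\{A:i\in A\}\geq c/L\}.
\]
It is determined by the previous rounds and has size at most $\ell=\lceil pT^2L/c\rceil$. Since $|B|\leq L$, removing the points outside $\Lambda_t$ from \eqref{eq:hit} leaves
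\begin{equation}\label{eq:likely}
\nu_t\{A:A\cap B\cap\Lambda_t\neq\emptyset\}\geq c .
\end{equation}

We name likely points by round and rank, so that the union bound does not involve $n$. A \emph{code} $\calC$ is a set of at most $L$ pairs $(u,j)$, with $0\leq u<r$ and $1\leq j\leq\ell$. The pair $(u,j)$ names the $j$th smallest member of $\Lambda_u$, if that member exists. Let $H_t(\calC)$ consist of the points outside $S_t$ that are named by pairs in $\calC$ with $u\leq t$. For a fixed code, this set is determined before round $t$.

Fix a code. Let $Y_t$ indicate that $A_t$ meets $H_t(\calC)$, and let $\mathcal E_t$ be the event that the conditional probability of $Y_t=1$, given the previous rounds, is at least $c$. Each hit adds a new named point to $S$, so $\sum_tY_t\leq L$. Successive conditioning gives
\[
2^{-L}\Pr\Bigl(\bigcap_{t<r}\mathcal E_t\Bigr)
\leq\E\prod_{t<r}\bigl(\mathbf 1_{\mathcal E_t}2^{-Y_t}\bigr)\leq(1-c/2)^r .
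\]

On $\mathcal B$, Proposition~\ref{prop:nested} gives nested position sets $B_0\supseteq\cdots\supseteq B_r$ of witnesses for $S_0,\ldots,S_r$. Form a code by listing the first occurrence of each point of $B_0$ that belongs to some $\Lambda_u$. For this code, $H_t(\calC)\supseteq B_t\cap\Lambda_t$ in every round. By \eqref{eq:likely}, all of its events $\mathcal E_t$ occur. There are at most $(1+r\ell)^L$ codes, and hence
\[
\Pr(\mathcal B)\leq\{2(1+r\ell)\}^Le^{-cr/2}.
\]
Here $r=\lceil CL\log(2T)\rceil$ and $\log\{2(1+r\ell)\}=O(\log C+\log(2T))$. The bound is at most $1/100$ when $C$ is large enough.

Outside $\mathcal B$, the algorithm either stops with the correct value or applies Proposition~\ref{prop:sample}(ii) with a fresh sample. Its success probability is at least $0.99\cdot0.65>0.64$. The majority of three independent runs is correct with probability greater than $2/3$. Inspecting $u$ points requires at most $u^p$ queries. This proves Theorem~\ref{thm:array}, and $p=1$ gives Theorem~\ref{thm:rand}.
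\end{proof}

\subsection{Proof of Corollary~\ref{cor:tight}}
\begin{proof}
Let $h:\{0,1\}^u\to\{0,1\}$ be total. On strings of length $2u$ with exactly $u$ ones, put $f(x)=h(x_1,\ldots,x_u)$. Every input $y$ of $h$ extends to the promised input $(y,1-y)$. On permutations of $[2u]$, let $f(x)$ be $h$ applied to the parities of $x_1,\ldots,x_u$. Here $y$ extends through $x_i=2i-y_i$ and $x_{u+i}=2i-1+y_i$. In both cases, a query to either problem can be simulated by at most two queries to the other. Thus $D$, $R$, and $Q$ are preserved up to constant factors.

\citet{pointer} construct total functions of unbounded complexity with $Q(h)=\widetilde O(D(h)^{1/4})$. The preprint of \citet{openai} constructs total functions that violate every bound $R(h)=O((1+Q(h))^\beta)$ with $\beta<4$. The two embeddings transfer these separations to the stated promises.
\end{proof}

\end{document}
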